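\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cum}{Cum}
\DeclareMathOperator{\vol}{vol}

\title[Dimension drop on lattices of rank two and three]{Dimension drop for random walks on lattices of rank two and three}
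\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study finitely supported random walks on irreducible lattices, including cocompact ones, in semisimple Lie groups of real rank two or three. Fix a support which generates a Zariski-dense semigroup and contains an element with nonzero Jordan projection. We prove that, for all weights outside a proper real analytic set, the hitting measure has dimension smaller than that of the Furstenberg boundary. For such supports, the singularity conjecture of Kaimanovich and Le Prince therefore holds in $\SL(3,\RR)$ and $\SL(4,\RR)$ for almost every choice of weights. The main step is a rigidity theorem valid for all weights: a hitting measure of full dimension is bounded by Lebesgue measure on every ball, up to a logarithmic factor.
\end{abstract}

\maketitle

\section{Introduction}

Brownian motion on the hyperbolic plane converges to the circle at infinity, and the law of its limit is Lebesgue measure. Furstenberg \cite{Fur} discovered that lattices can imitate this behaviour. Every lattice $\Gamma$ in a semisimple Lie group $G$ carries a probability measure $\mu$ for which the random walk $w_n=g_1\cdots g_n$ has a smooth \emph{hitting measure} $\nu$ on the \emph{Furstenberg boundary} $B=G/P$. The measures $\mu$ that he constructed have infinite support.

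For a general $\mu$, this comparison between $\Gamma$ and $G$ raises two questions. The first is whether $(B,\nu)$ is the Poisson boundary of the walk. After work of Ledrappier \cite{Led} and Kaimanovich \cite{Kai} under moment conditions, Chawla, Forghani, Frisch and Tiozzo \cite{CFFT} proved that it is whenever $\mu$ has finite entropy. The second question is whether $\nu$ lies in the Lebesgue class. The \emph{singularity conjecture} of Kaimanovich and Le Prince \cite{KLP} predicts that $\nu$ is singular if $\mu$ is finitely supported. It fails for dense subgroups \cite{BPS,Bou}, and is now stated for discrete ones.

Much is known in rank one. The non-uniform case goes back to Guivarc'h and Le Jan \cite{GLJ}. Cocompact Fuchsian groups were recently settled by B\'enard \cite{Ben} and by Kosenko and Tiozzo \cite{KT26}, and Bogachev \cite{Bog} treated cocompact real hyperbolic lattices with a convex cocompact codimension-one subgroup. These recent proofs use either the first cohomology of $\Gamma$ or walls in its Cayley graph, and property (T) rules out both. In higher rank, singularity is known for subgroups of infinite covolume in groups with property (T), by Kim and Zimmer \cite{KZ} and, for symmetric walks, by Lee, Van Limbeek and Tiozzo \cite{LVT}. For lattices, \cite{KLP} gives singular examples, obtained by choosing the support so that the drift is large compared with the entropy.

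In this paper we treat lattices of rank two and three, with the support fixed in advance. Throughout, $G$ is the identity component of a semisimple real algebraic group without compact factors, $r\geq2$ is its real rank, and $d=\dim B$. We fix an irreducible lattice $\Gamma<G$ and a finite set $S\subset\Gamma$ which generates a Zariski-dense semigroup. Let $\Delta$ be the open simplex of probability measures with support $S$. We write $\dim\nu$ for the infimum of the Hausdorff dimensions of sets of full $\nu$-measure, so that $\dim\nu<d$ implies singularity. Let $J(g)$ be the Jordan projection of $g$. It is nonzero exactly when $\mathrm{Ad}(g)$ has an eigenvalue off the unit circle.

\begin{theorem}\label{T:main}
Suppose that $r\in\{2,3\}$. Then
$$\cE:=\{\mu\in\Delta\ :\ \dim\nu=d\}$$
is a closed real analytic subset of $\Delta$. If $J(s)\neq0$ for some $s\in S$, then $\cE$ is nowhere dense and has Lebesgue measure zero. If moreover $S=S^{-1}$, the same holds within the simplex of symmetric measures.
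\end{theorem}

When $\Gamma$ is cocompact, the condition on $S$ only asks for one element of infinite order. Combining the theorem with \cite{KZ}, we obtain the following.

\begin{corollary}\label{C:SL}
Let $n\in\{3,4\}$, and let $S\subset\SL(n,\RR)$ be a finite set which generates a discrete Zariski-dense subgroup and contains a matrix of spectral radius greater than $1$. Then the hitting measure is singular for an open, dense, full measure set of weights on $S$.
\end{corollary}

We do not prove that $\cE$ is empty, so these statements fall short of the full conjecture. They are deduced from a rigidity theorem which holds for every choice of weights. Let $h$ be the asymptotic entropy of the walk, $\lambda$ its Lyapunov vector, and $\chi$ the sum of the positive roots, counted with multiplicity. One always has $h\leq\chi(\lambda)$.

\begin{theorem}\label{T:rigid}
Suppose that $r\in\{2,3\}$. For every $\mu\in\Delta$, the following are equivalent:
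\begin{enumerate}
\item $\dim\nu=d$;
\item $h=\chi(\lambda)$;
\item there is $C$ such that every ball $V\subset B$ of radius $\epsilon<1/2$ satisfies
$$\nu(V)\leq C\epsilon^d|\log\epsilon|^{r-1}.$$
\end{enumerate}
If they hold, then for every $\gamma\in\Gamma$,
\begin{equation}\label{E:hit}
\PP(w_n=\gamma\textup{ for some }n\geq0)\leq e^{-\chi(J(\gamma))}.
\end{equation}
\end{theorem}

Thus a single group element can force dimension drop. For instance, the simple random walk on $S$ has $\dim\nu<d$ as soon as one generator satisfies $\chi(J(s))>\log\#S$.

For cocompact lattices of rank one, results of this kind follow from the work of Blach\`ere, Ha\"issinsky and Mathieu \cite{BHM} and from Gou\"ezel's theorem on the analyticity of the entropy \cite{Gou}. The analogue of \eqref{E:hit} is the criterion used in \cite{KT22}. That theory rests on the hyperbolicity of the group. In higher rank, the walk has room to wander inside a flat, and we need a different argument.

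As in \cite{CFFT}, we run the walk in both directions of time and consider the flat joining its two limit points. This flat projects to an orbit of the diagonal group in $\Gamma\backslash G$, so a function $\varphi$ of mean zero on $\Gamma\backslash G$ becomes a random function on $\RR^r$. Assuming $h=\chi(\lambda)$, we proceed in three steps.

\begin{enumerate}
\item The mean of this random function decays exponentially with the distance from the path of the walk. The reason is that the past and the future are independent, and are moved by two commuting root groups. Integrating the mean over a cross-section of the flat gives a number $b(\varphi)$, the \emph{bias}, which depends analytically on $\mu$.
\item If the bias vanishes for all $\varphi$, then $\nu$ satisfies the bound in Theorem \ref{T:rigid}(3).
\item The bias does vanish. In $n$ steps the walk explores a region of volume $n^{(r+1)/2}$, over which $\varphi$ has integral about $n\,b(\varphi)$. For a Haar-random orbit, this integral has size $n^{(r+1)/4}$. A pin-down estimate shows that the two laws are too close in relative entropy for this discrepancy to occur.
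\end{enumerate}

Only the last step uses $r\leq3$. It is modelled on the proofs that directed polymers in dimensions $1+1$ and $1+2$ are always strongly disordered, due to Comets and Vargas \cite{CV} and Lacoin \cite{Lac}. In particular, the idea of testing against a quadratic form in the borderline case $r=3$ comes from \cite{Lac}. The first step combines the multiple mixing theorem of Bj\"orklund, Einsiedler and Gorodnik \cite{BEG} with the box norm inequality familiar from combinatorics \cite{Gow}.

\section{Semisimple Lie groups}\label{S:Lie}

We write $X\lesssim X'$ for $X\leq CX'$. The positive constants $c,C$ may change from line to line. They may depend on $G,\Gamma,\mu$ and on parameters already fixed. They depend on a test function $\varphi$ only when a subscript says so.

\subsection{The Cartan decomposition}

Fix an Iwasawa decomposition $G=KAN$, with $A=\exp\fa$ and closed positive chamber $\fa^+$. Let $M$ be the centralizer of $A$ in $K$, let $P=MAN$, and let $P^-$ be the opposite parabolic subgroup. We give $G$ a left-invariant Riemannian metric which is right $K$-invariant. The \emph{Cartan projection} $\kappa(g)\in\fa^+$ is defined by $g\in Ke^{\kappa(g)}K$, and $J(g)=\lim\kappa(g^n)/n$. The \emph{Iwasawa cocycle} is defined by $gk\in Ke^{\sigma(g,kP)}N$ for $k\in K$.

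We denote by $m$ the $K$-invariant probability measure on $B=G/P$, and also the one on $\check B=G/P^-$. Put $\cJ_g=d(gm)/dm$. For $R\geq1$ and $\eta\in B$,
\begin{equation}\label{E:sum}
\sum_{\gamma\in\Gamma,\ |\kappa(\gamma)|\leq R}e^{-\chi(\kappa(\gamma))}\cJ_\gamma(\eta)\lesssim R^r.
\end{equation}
Indeed, the summand changes by a bounded factor when $\gamma$ is multiplied on the right by a bounded element. By discreteness, the sum is therefore dominated by the corresponding Haar integral. The Haar density in Cartan coordinates is $O(e^{\chi(a)})$, and $\int_K\cJ_{kg}(\eta)\,dk=1$.

\subsection{Flats and boundary points}

A pair $(\xi,\eta)\in\check B\times B$ is \emph{transverse} if it equals $(gP^-,gP)$ for some $g\in G$. Such a $g$ is unique up to $MA$. We let $s(\xi,\eta)\in G/M$ be the unique choice lying in $KN^-$, where $N^-$ is the unipotent radical of $P^-$.

Let $\delta(\xi,\eta)\in[0,1]$ be the usual gauge of transversality: the product, over the $r$ fundamental proximal representations, of the distance from the line defined by $\eta$ to the hyperplane defined by $\xi$. It is Lipschitz, and positive exactly on transverse pairs. We use two standard facts; see \cite{BQ} for this formalism.

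\begin{itemize}
\item[(F1)] The matrix norm of $s$ and its first derivatives are $O(\delta^{-C})$. For $|a|\leq1$, the density of $dm\,dm\,da$ with respect to Haar measure, in the coordinates $s(\xi,\eta)e^a$, obeys the same bounds. Also, $(m\otimes m)(\delta<\epsilon)\lesssim\epsilon^c$.
\item[(F2)] For $g=ke^{\kappa(g)}k'$, put $\xi_g=k'^{-1}P^-$ and $B_g^\epsilon=\{\eta:\delta(\xi_g,\eta)\geq\epsilon\}$. On $B_g^\epsilon$ we have $|\sigma(g,\eta)-\kappa(g)|\lesssim1+|\log\epsilon|$. If $\varrho\leq e^{-\alpha(\kappa(g))}$ for all positive roots $\alpha$, then $gB_g^\epsilon$ is covered by $O(\epsilon^{-C}e^{-\chi(\kappa(g))}\varrho^{-d})$ balls of radius $\varrho$.
\end{itemize}
The last assertion holds because, in exponential coordinates on $kN^-P$, the set $gB_g^\epsilon$ lies in a box with side $O(\epsilon^{-C}e^{-\alpha(\kappa(g))})$ along the root space $\fg_{-\alpha}$.

\subsection{Mixing}

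Let $Y=\Gamma\backslash G$, with its Haar probability measure.

\begin{definition}
A \emph{test function} is a smooth, right $M$-invariant function $\varphi:Y\to\RR$ which has mean zero and is constant outside a compact set.
\end{definition}

Since $\Gamma$ is irreducible, \cite[Theorem 1.1]{BEG} applies. For each $q$, it gives $c>0$ and a Sobolev norm $\cS$ such that
\begin{equation}\label{E:mix}
\Big|\int_Y\prod_{i=1}^q\varphi_i(yg_i)\,dy-\prod_{i=1}^q\int_Y\varphi_i\Big|\lesssim e^{-c\min_{i\neq j}\dist(g_i,g_j)}\prod_{i=1}^q\cS(\varphi_i)
\end{equation}
for $\varphi_i\in C_c^\infty(Y)$ and $g_i\in G$. By multilinearity we may add constants to the $\varphi_i$, counting their absolute values in the norm. For $q=2$, one can use a $C^k$ norm in place of $\cS$. From now on, $\cS$ is a norm which works for $q\leq4$. It dominates the supremum and Lipschitz norms. Any Sobolev norm of a product of translates of fixed functions grows at most exponentially in the size of the translations.

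For a test function $\varphi$, put
$$C_\varphi(a)=\int_Y\varphi(y)\varphi(ye^a)\,dy,\qquad\|\varphi\|_*^2=\int_\fa|C_\varphi(a)|\,da.$$
By \eqref{E:mix}, $C_\varphi$ decays exponentially. More generally, the joint cumulants satisfy
\begin{equation}\label{E:cum}
\big|\Cum\big(\varphi(\cdot\,g_1),\dots,\varphi(\cdot\,g_q)\big)\big|\lesssim_{\varphi,q}e^{-cD},\qquad D=\max_{i,j}\dist(g_i,g_j).
\end{equation}
This is the clustering argument of \cite{BG}. Given $\epsilon>0$, the points $g_i$ split into at least two clusters which are $D'$ apart and have diameter at most $\epsilon D'$, for some $D'\geq c(\epsilon,q)D$. For small $\epsilon$, \eqref{E:mix} shows that all joint moments factor over the clusters up to $O_\varphi(e^{-cD'})$. Exact factorization would make the cumulant zero, and \eqref{E:cum} follows.

Expanding moments in cumulants, we see that if one of the $g_i$ is at distance at least $D$ from all the others, then
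\begin{equation}\label{E:isolated}
\Big|\int_Y\prod_{i=1}^q\varphi(yg_i)\,dy\Big|\lesssim_{\varphi,q}e^{-cD}.
\end{equation}

\subsection{A bilinear estimate}

If $a\in\fa^+$ is large, the function $\varphi(\Gamma s(\xi,\eta)e^a)$ oscillates only in $\eta$. If $a$ is close to $\ker\chi$, it oscillates in both variables, and we now show that it is then almost orthogonal to every product function.

\begin{proposition}\label{P:bilinear}
Fix $Q\geq1$. Let $\varphi$ be a test function, and let $a,a'\in\fa$ satisfy $|\chi(a)|\leq Q$ and $|a'|\leq Q|a|$. Put
$$\Phi_1(y)=\varphi(ye^a),\qquad\Phi_2(y)=\varphi(ye^a)\varphi(ye^{a'})-C_\varphi(a'-a).$$
For measurable functions $f,f'$ bounded by $1$, let
$$I_i=\iint f(\xi)f'(\eta)\,\Phi_i(\Gamma s(\xi,\eta))\,dm(\xi)\,dm(\eta).$$
Then $|I_1|\lesssim\cS(\varphi)e^{-c|a|}$ and $|I_2|\lesssim_\varphi e^{-c|a|}$.
\end{proposition}

\begin{proof}
We may assume that $t=|a|$ is large and that $\cS(\varphi)=1$. Since $\chi$ is a combination of the simple roots with positive coefficients, there are simple roots $\alpha,\beta$ with $\alpha(a)\geq ct$ and $\beta(a)\leq-ct$. Choose one-parameter subgroups $u(x)$ in $\exp\fg_{-\alpha}$ and $v(z)$ in $\exp\fg_\beta$. They commute, because $\beta-\alpha$ is neither zero nor a root. Hence
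\begin{equation}\label{E:separate}
gu(x)v(z)P=gu(x)P,\qquad gu(x)v(z)P^-=gv(z)P^-.
\end{equation}

Let $\epsilon>0$ be small. In $I_1$, insert a Lipschitz cutoff removing the pairs with $\delta\leq e^{-\epsilon t}$, and average $\Phi_1$ smoothly over right translations by elements of $A$ of size at most $e^{-\epsilon t}$. By (F1), up to an error $O(e^{-c\epsilon t})$ we obtain
$$\int_G\theta(g)f(gP^-)f'(gP)\Phi_1(\Gamma g)\,dg.$$
Here $\theta\geq0$ has integral at most $1$ and is supported in a ball of radius $C\epsilon t$. Its supremum and Lipschitz norms are $O(e^{C\epsilon t})$. In particular, $\sum_{\gamma\in\Gamma}\theta(\gamma g)\lesssim e^{C\epsilon t}$ for all $g$.

Let $x,z$ be independent and uniform in $[0,e^{-C'\epsilon t}]$. Substitute $gu(x)v(z)$ for $g$, and then replace $\theta(gu(x)v(z))$ by $\theta(g)$. For a large constant $C'$, this costs $O(e^{-\epsilon t})$. By \eqref{E:separate}, we are left with
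$$I'=\int_G\theta(g)\,\EE_{x,z}\big[f(gv(z)P^-)f'(gu(x)P)\Phi_1(\Gamma gu(x)v(z))\big]\,dg.$$
Apply the Cauchy--Schwarz inequality once in each variable. The fourth power of the absolute value of the inner expectation is at most
$$\EE\prod_{i,j\in\{1,2\}}\Phi_1(\Gamma gu(x_i)v(z_j)),$$
where $x_1,x_2,z_1,z_2$ are independent copies. This is a nonnegative function on $Y$, so H\"older's inequality gives
\begin{equation}\label{E:box}
|I'|^4\lesssim e^{C\epsilon t}\,\EE\int_Y\prod_{i,j}\varphi(yu(x_i)v(z_j)e^a)\,dy.
\end{equation}
Now $e^{-a}u(x)v(z)e^a=u(e^{\alpha(a)}x)v(e^{-\beta(a)}z)$. Thus, outside an event of probability $O(e^{-ct})$, the four elements $u(x_i)v(z_j)e^a$ are at mutual distance at least $ct$, with $c$ independent of the small parameter $\epsilon$. By \eqref{E:mix}, $|I'|^4\lesssim e^{C\epsilon t-ct}$. Choosing $\epsilon$ small proves the bound for $I_1$.

We turn to $I_2$. The test function $\varphi\cdot\varphi(\cdot\,e^{a'-a})-C_\varphi(a'-a)$ has norm $O_\varphi(e^{C|a'-a|})$. So the first bound applies if $|a'-a|\leq\epsilon't$, for a small constant $\epsilon'$. Otherwise we discard $C_\varphi(a'-a)$, which is exponentially small, and repeat the argument above. The product in \eqref{E:box} now has four more factors, at the points $u(x_i)v(z_j)e^{a'}$. Each element $e^{-a}u(x)v(z)e^{a'}$ has the same eigenvalues as $e^{a'-a}$, since $u(x)v(z)$ lies in a unipotent group normalized by $A$. Hence $u(x_1)v(z_1)e^a$ is at distance at least $ct$ from the new points as well, and \eqref{E:isolated} completes the proof.
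\end{proof}

\section{Random walks and entropy}\label{S:entropy}

\subsection{Products of random matrices}

Let $\mu\in\Delta$, let $(g_i)$ be independent with law $\mu$, and put $w_n=g_1\cdots g_n$. We recall the classical theory of Furstenberg, Guivarc'h--Raugi, Le Page and Goldsheid--Margulis, for which we refer to \cite{BQ}.

There is a unique $\mu$-stationary probability measure $\nu$ on $B$. The vector $\lambda=\iint\sigma\,d\mu\,d\nu$ lies in the interior of $\fa^+$ and depends continuously on $\mu\in\Delta$. Almost surely, $\kappa(w_n)/n\to\lambda$. Uniformly in $\eta,\eta'\in B$ and $\xi\in\check B$, we have:
\begin{itemize}
\item[(R1)] $\EE\dist(w_n\eta,w_n\eta')\lesssim e^{-cn}$;
\item[(R2)] $\nu\{\delta(\xi,\cdot)<\epsilon\}\lesssim\epsilon^c$;
\item[(R3)] $\PP\big(\max_{j\leq n}|\sigma(g_j\cdots g_1,\eta)-j\lambda|\geq T\big)\lesssim e^{-cT^2/n}$.
\end{itemize}
For (R3), note that by (R1) the centered cocycle differs by a bounded amount from a martingale with bounded increments, and apply Azuma's inequality. The same facts hold for the reflected measure $\check\mu(g)=\mu(g^{-1})$ acting on $\check B$, with stationary measure $\check\nu$.

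\subsection{Entropy}

The \emph{asymptotic entropy} is $h=\lim H(\mu^{*n})/n=\inf H(\mu^{*n})/n$. By the Shannon theorem for random walks \cite{KV}, $-\frac1n\log\mu^{*n}(w_n)\to h$ almost surely.

\begin{definition}
We call $\mu$ \emph{extremal} if $h=\chi(\lambda)$.
\end{definition}

Both sides are unchanged by reflection, so $\mu$ is extremal if and only if $\check\mu$ is. Let $m_n=\mu^{*n}*m$, and let $\rho_n=dm_n/dm$. The next lemma is a quantitative form of the pin-down principle of \cite{CFFT}: a boundary point determines $w_n$ up to entropy $O(\log n)$, because flats have polynomial growth.

\begin{lemma}\label{L:pin}
For every $\mu\in\Delta$,
$$0\leq\int\log\rho_n\,dm_n\leq n(\chi(\lambda)-h)+r\log n+C.$$
In particular, $h\leq\chi(\lambda)$.
\end{lemma}

\begin{proof}
Let $\tilde\eta=w_n\eta'$, where $\eta'$ is independent of $w_n$ and has law $m$. The pair $(w_n,\tilde\eta)$ has law $\mu^{*n}(\gamma)\cJ_\gamma(\eta)\,dm(\eta)$. By Jensen's inequality and \eqref{E:sum},
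$$\EE\log\frac{\rho_n(\tilde\eta)}{\mu^{*n}(w_n)e^{\chi(\kappa(w_n))}}\leq\log\int\rho_n\sum_{\gamma\in S^n}e^{-\chi(\kappa(\gamma))}\cJ_\gamma\,dm\leq r\log n+C.$$
The left side equals $\int\log\rho_n\,dm_n+H(\mu^{*n})-\EE\chi(\kappa(w_n))$, and $H(\mu^{*n})\geq nh$. By (F2) and (R2), $\kappa(g)-\int\sigma(g,\eta)\,d\nu(\eta)$ is bounded uniformly in $g$. Hence $\EE\kappa(w_n)=n\lambda+O(1)$, which gives the upper bound. The lower bound is the positivity of relative entropy.
\end{proof}

\begin{lemma}\label{L:density}
If $\mu$ is extremal, then for every $\epsilon>0$ there is $c>0$ such that $m_n(\rho_n>e^{\epsilon n})\lesssim e^{-cn}$.
\end{lemma}

\begin{proof}
Let $\cP f=\sum_\gamma\mu(\gamma)\cJ_\gamma\cdot f\circ\gamma^{-1}$, so that $\rho_n=\cP^n1$. For a large integer $q$, split $\cP^q=\cP'+\cP''$, where $\cP'$ collects the $\gamma$ with $\mu^{*q}(\gamma)\leq e^{\epsilon q-\chi(\kappa(\gamma))}$. By extremality, their total mass $\pi_q$ tends to $1$.

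On $L^1(m)$, the two operators have norms $\pi_q$ and $1-\pi_q$. On $L^\infty(m)$, their norms are at most $e^{2\epsilon q}$, by \eqref{E:sum}, and $(1-\pi_q)e^{Cq}$. With $\vartheta=1-1/p$, interpolation gives
$$\|\cP^q\|_{L^p\to L^p}\leq\pi_q^{1-\vartheta}e^{2\epsilon q\vartheta}+(1-\pi_q)e^{Cq\vartheta}.$$
At $\vartheta=0$ the right side equals $1$, and its derivative is less than $3\epsilon q$ when $q$ is large. So it is at most $e^{3\epsilon q\vartheta}$ for some $p>1$. It follows that $\int\rho_n^{p-1}\,dm_n\lesssim e^{3\epsilon n(p-1)}$. Markov's inequality proves the claim with $4\epsilon$ in place of $\epsilon$.
\end{proof}

The last lemma of this section is the usual covering argument, as in \cite{KLP}.

\begin{lemma}\label{L:dim}
If $\mu$ is not extremal, then $\dim\nu<d$.
\end{lemma}

\begin{proof}
The limit point of the walk can be written as $w_n\eta_n$, where $\eta_n$ has law $\nu$ and is independent of $w_n$. Fix $\epsilon>0$. Almost surely, for all large $n$,
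$$\mu^{*n}(w_n)\geq e^{-(h+\epsilon)n},\qquad|\kappa(w_n)-n\lambda|\leq\epsilon n,\qquad\delta(\xi_{w_n},\eta_n)\geq e^{-\epsilon n},$$
where the last bound follows from (R2) and the Borel--Cantelli lemma. At most $e^{(h+\epsilon)n}$ group elements satisfy the first condition. Let $L=1+\max_\alpha\alpha(\lambda)$. By (F2), the limit point eventually lies in a deterministic union of $e^{(h-\chi(\lambda)+dL+C\epsilon)n}$ balls of radius $e^{-Ln}$. Letting $\epsilon\to0$, we get $\dim\nu\leq d-(\chi(\lambda)-h)/L$.
\end{proof}

\section{The random walk along its flat}\label{S:flat}

\subsection{Slabs}

Let $\omega=(g_i)_{i\in\mathbb Z}$ be the bilateral sequence of increments, let $U$ be the shift, and let $\cF_j$ be the $\sigma$-algebra generated by $(g_i)_{i\leq j}$. The forward walk has a limit $\eta\in B$, of law $\nu$, which depends on $(g_i)_{i\geq1}$. The backward walk $w_{-n}=g_0^{-1}\cdots g_{1-n}^{-1}$ has an $\cF_0$-measurable limit $\xi\in\check B$, of law $\check\nu$. They are independent and almost surely transverse, and $(\xi,\eta)\circ U^j=w_j^{-1}(\xi,\eta)$.

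Put $s=s(\xi,\eta)$ and $y=\Gamma s\in Y/M$. We define the \emph{position} $a_j\in\fa$ of the walk in its flat by $w_j\,(s\circ U^j)=se^{a_j}$. Then
$$y\circ U^j=ye^{a_j},\qquad a_{j+i}=a_j+a_i\circ U^j.$$
By our normalization of $s$, the vector $-a_j$ is the Iwasawa cocycle of $(w_j^{-1},\xi)$ relative to $P^-$. Thus $a_j$ is $\cF_{\max(j,0)}$-measurable, has bounded increments, and satisfies (R3) with drift $\lambda$.

\begin{definition}
Let $\ell_j=\sup_{i\leq j}\chi(a_i)$. The \emph{slab} at time $j$ is
$$\Pi_j=\{a\in\fa\ :\ \ell_{j-1}<\chi(a)\leq\ell_j\}.$$
\end{definition}

The slabs partition $\fa$, and $\Pi_j=a_j+\Pi_0\circ U^j$. We have $\Pi_0=\{-\tau<\chi\leq0\}$, where $\tau=\ell_0-\ell_{-1}\geq0$ is bounded and $\cF_0$-measurable. By the ergodic theorem, $\EE\tau=\chi(\lambda)>0$.

\begin{lemma}[Locality]\label{L:local}
Let $\omega'$ be obtained from $\omega$ by resampling the increments with $|i|>n$ independently from a fixed measure in $\Delta$. Denote by $y',\tau'$ the corresponding variables. For every test function $\varphi$ and every $t\in\fa$,
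$$\EE|\varphi(ye^t)-\varphi(y'e^t)|\lesssim\cS(\varphi)e^{C|t|-cn},\qquad\EE|\tau-\tau'|\lesssim e^{-cn}.$$
\end{lemma}

\begin{proof}
By (R1), outside an event of exponentially small probability, resampling moves $\eta$ and each of the points $\xi\circ U^i$, for $-n/2\leq i\leq0$, by at most $e^{-cn}$. By (R2), we may also assume that $\delta(\xi,\eta)\geq e^{-\epsilon n}$ for a small $\epsilon$. The first bound then follows from (F1).

By (R3), outside another such event, the suprema defining $\ell_0$ and $\ell_{-1}$ are attained in $[-n/2,0]$ for both sequences. In this range, $a_i$ is a sum of at most $n$ Lipschitz functions of the points $\xi\circ U^i$ above. This gives the second bound.
\end{proof}

\begin{proposition}\label{P:decor}
Suppose that $\mu$ is extremal, and let $a,a',\Phi_1,\Phi_2$ be as in Proposition \ref{P:bilinear}. Let $X$ be $\cF_0$-measurable and let $X'$ be a function of $(g_i)_{i\geq1}$, both bounded by $1$. Then
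$$|\EE[XX'\Phi_1(y)]|\lesssim\cS(\varphi)e^{-c|a|},\qquad|\EE[XX'\Phi_2(y)]|\lesssim_\varphi e^{-c|a|}.$$
\end{proposition}

\begin{proof}
Let $n=\lceil C'|a|\rceil$. Put $\tilde\eta=w_n\eta'$ and $\tilde\xi=w_{-n}\xi'$, where $\eta',\xi'$ are new independent points of law $m$. If $C'$ is large, the proof of Lemma \ref{L:local} lets us replace $(\xi,\eta)$ by $(\tilde\xi,\tilde\eta)$ in $\Phi_i$, with an error exponentially small in $|a|$. By Lemma \ref{L:density}, we may also discard the event $\rho_n(\tilde\eta)>e^{\epsilon n}$ and its analogue for $\tilde\xi$.

The pairs $(X,\tilde\xi)$ and $(X',\tilde\eta)$ are independent. So what remains is the integral $I_i$ of Proposition \ref{P:bilinear}, for two functions $f,f'$ bounded by $e^{\epsilon n}$. The exponent in that proposition does not depend on $\epsilon$, and it suffices to take $\epsilon$ small.
\end{proof}

\subsection{The bias}

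\begin{definition}
For a test function $\varphi$ and $t\in\fa$, put $f_t=\one_{\Pi_0}(t)\,\varphi(ye^t)$ and
$$b^k_\mu(\varphi)=\int_{|t|\leq k}\EE f_t\,dt.$$
The \emph{bias} of $\varphi$ is $b_\mu(\varphi)=\lim_{k\to\infty}b_\mu^k(\varphi)$, when the limit exists.
\end{definition}

\begin{proposition}\label{P:analytic}
Every extremal $\mu_0$ has a neighborhood $\mathcal U$ in $\Delta$ on which the bias exists for all test functions, and
\begin{equation}\label{E:tail}
|b_\mu(\varphi)-b_\mu^k(\varphi)|\lesssim\cS(\varphi)e^{-ck}.
\end{equation}
The functions $\mu\mapsto b_\mu(\varphi)$ extend holomorphically to a complex neighborhood of $\mu_0$ which does not depend on $\varphi$.
\end{proposition}

\begin{proof}
Assume that $\cS(\varphi)=1$, and write $\EE_0$ for expectation under $\mu_0$. For complex weights $\mu$ on $S$ with sum $1$, put
$$L_n=\prod_{|i|\leq n}\frac{\mu(g_i)}{\mu_0(g_i)},\qquad p_{k,n}(\mu)=\int_{|t|\leq k}\EE_0[L_nf_t]\,dt.$$
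Then $p_{k,n}$ is a polynomial in $\mu$. Given $\epsilon>0$, we have $|L_n|\leq e^{\epsilon n}$ for all $n\geq1$ on a small complex neighborhood of $\mu_0$.

The variable $L_{n+1}-L_n$ is orthogonal to all functions of $(g_i)_{|i|\leq n}$. Hence Lemma \ref{L:local} gives
$$|p_{k,n+1}-p_{k,n}|\lesssim e^{\epsilon n+Ck-cn}.$$
Moreover, $L_n\one_{\Pi_0}(t)$ is the product of a function of the past and a function of the future, and it vanishes unless $\chi(t)=O(1)$. Hence Proposition \ref{P:decor} gives
$$|p_{k',n}-p_{k,n}|\lesssim e^{\epsilon n-ck}\qquad\text{for }k'\geq k.$$
Choose an integer $Q$ large, and then $\epsilon$ small. The polynomials $p_{k,Qk}$ converge uniformly and exponentially fast, so their limit is holomorphic. Finally, for real $\mu$ we have $p_{k,n}(\mu)\to b_\mu^k(\varphi)$ as $n\to\infty$, by Lemma \ref{L:local} applied to $\mu$ with resampling from $\mu_0$. The two displayed bounds now identify the limit with $b_\mu(\varphi)$ and prove \eqref{E:tail}.
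\end{proof}

\begin{proposition}\label{P:ball}
Let $\mu\in\mathcal U$, and suppose that $b_\mu(\varphi)=0$ for every test function $\varphi$. Then $\nu$ satisfies condition \textup{(3)} of Theorem \ref{T:rigid}.
\end{proposition}

\begin{proof}
Choose $\tau_0>0$ with $\PP(\tau\geq\tau_0)>0$. By (R2) for $\check\nu$, there is $\delta_0>0$ such that the event
$$\Omega_{\eta_0}=\{\tau\geq\tau_0,\ \delta(\xi,\eta_0)\geq\delta_0\}\in\cF_0$$
has probability bounded below, uniformly in $\eta_0\in B$.

Let $V$ be the ball of radius $e^{-R}$ around $\eta_0$, with $R$ large. Consider the points $\Gamma s(\xi',\eta')e^t$ with $\delta(\xi',\eta_0)\geq\delta_0$, $\eta'\in V$ and $|t|\leq1$. There is an $M$-invariant function $\psi\geq0$ on $Y$, supported in a fixed compact set, which is at least $1$ at all these points and satisfies $\int\psi\lesssim e^{-dR}$ and $\cS(\psi)\lesssim e^{CR}$.

Since $\eta$ is independent of $\Omega_{\eta_0}$, applying \eqref{E:tail} to $\psi-\int\psi$ gives, for $k\geq1$,
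$$\nu(V)\lesssim\int_{|t|\leq k}\EE\big[\one_{\Pi_0}(t)\psi(ye^t)\big]\,dt\lesssim k^{r-1}e^{-dR}+e^{CR-ck}.$$
Take $k$ to be a large multiple of $R$.
\end{proof}

\section{The fluctuation argument}\label{S:fluct}

Until the final subsection, we assume that $\mu$ is extremal and $r\in\{2,3\}$, and we write $b=b_\mu$. Our goal is to prove that $b=0$. A quantity is \emph{negligible} if it is $O_\varphi(n^{-Q})$ for every $Q$.

\subsection{Averages over parabolic boxes}

Write $a\in\fa$ as $a=u\lambda+v$, with $u\in\RR$ and $v\in\ker\chi$. For a large constant $C_0$, fix a smooth function $0\leq\psi\leq1$ supported in $[1,2]\times\{|v|\leq2C_0\}$ and equal to $1$ on $[\frac65,\frac95]\times\{|v|\leq C_0\}$. Define
$$\psi_n(a)=\frac1n\,\psi\Big(\frac un,\frac v{\sqrt n}\Big),\qquad W_n=\sum_{n/2\leq j\leq3n}\psi_n(a_j).$$
We have $|\nabla\psi_n|\lesssim n^{-3/2}$ and $\|\psi_n\|_2^2\lesssim n^{(r-3)/2}$. For large $n$, every positive root is at least $cn$ on the support of $\psi_n$. By (R3), we can choose $C_0$ so that
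\begin{equation}\label{E:W}
\PP(W_n\geq1/3)\geq9/10\qquad\text{for all large }n.
\end{equation}
Given a test function $\varphi$, we consider the function on $Y$
$$Z_n=\int_\fa\psi_n(a)\,\varphi(\cdot\,e^a)\,da.$$
By Young's inequality,
\begin{equation}\label{E:Haar}
\|Z_n\|_{L^2(Y)}\lesssim\|\varphi\|_*\,n^{(r-3)/4}.
\end{equation}
Along the random walk, $Z_n$ has fluctuations of at most the same order, but they are centered at $b(\varphi)W_n$.

\begin{lemma}\label{L:Z}
Let $T_0=n^{1/100}$ and $q=\lceil n^{1/50}\rceil$. Uniformly over $x\in\fa$ with $|x|\leq T_0$,
\begin{align}
\|Z_n(ye^x)-b(\varphi)W_n\|_{L^2(\PP)}&\leq C\|\varphi\|_*\,n^{(r-3)/4}+O_\varphi(n^{-1/4}),\label{E:Z2}\\
\big\|\EE[Z_n(ye^x)\mid\cF_q]-b(\varphi)\EE W_n\big\|_{L^1(\PP)}&=O_\varphi(n^{-1/4}).\label{E:Z1}
\end{align}
\end{lemma}

\begin{proof}
Decompose $\fa$ into slabs. By (R3), outside an event of negligible probability,
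$$Z_n(ye^x)=\sum_{n/2\leq j\leq3n}\int_\fa\psi_n(a_j+t-x)\,f_t\circ U^j\,dt.$$
Only $|t|\lesssim n$ contributes. We split this sum into a \emph{near part}, where $|t|\leq T_0$, and a \emph{far part}.

\emph{The near part.} Replacing $\psi_n(a_j+t-x)$ by $\psi_n(a_{j-q})$ costs $O_\varphi(qT_0^2n^{-1/2})$ in total. We are left with $\sum_j\psi_n(a_{j-q})X_j$, where $X_j=\int_{|t|\leq T_0}f_t\circ U^j\,dt$. We have $|X_j|\lesssim_\varphi T_0^2$, and $\EE X_j-b(\varphi)$ is negligible by \eqref{E:tail}.

By Lemma \ref{L:local}, we may replace $X_j$ by its conditional expectation given $(g_i)_{|i-j|<q}$, at negligible cost. After this change, the variables $\psi_n(a_{j-q})(X_j-\EE X_j)$ are orthogonal whenever their indices differ by at least $2q$. Their sum therefore has second moment $O_\varphi(qT_0^4/n)$. Since $\sum_j\psi_n(a_{j-q})=W_n+O(qn^{-1/2})$, the near part equals $b(\varphi)W_n+O_\varphi(n^{-1/4})$ in $L^2$.

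\emph{The conditional mean.} The factor $\psi_n(a_j+t-x)\one_{\Pi_j}(a_j+t)$ is $\cF_j$-measurable, and $j\geq q$. By Proposition \ref{P:decor} at time $j$, the conditional expectation of the far part given $\cF_q$ is negligible in $L^1$. By (R1), resampling $(g_i)_{i\leq q}$ changes each $a_j$ by $O(q)$ in mean. Thus $\EE[W_n\mid\cF_q]=\EE W_n+O(qn^{-1/2})$ in $L^1$. This proves \eqref{E:Z1}.

\emph{The far part.} For $T\in\{T_0,2T_0,4T_0,\dots\}$, let $\Sigma_T$ be the set of points $a$ such that $\psi_n(a-x)\neq0$ and, for some $j\in[n/2,3n]$, we have $a\in\Pi_j$ and $T<|a-a_j|\leq2T$. The far part is the sum over $T$ of
$$R_T=\int_{\Sigma_T}\psi_n(a-x)\varphi(ye^a)\,da.$$
Expand $\EE R_T^2$ as an integral over pairs $a\in\Pi_j$, $a'\in\Pi_{j'}$ with $j\leq j'$. Parametrize both points by their positions relative to $a_{j'}$. All factors except $\varphi(ye^a)\varphi(ye^{a'})$ are then $\cF_{j'}$-measurable. Let $Q$ be a large constant.

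If $j'-j\geq QT$, Lemma \ref{L:local} at time $j$ lets us replace $\varphi(ye^a)$ by a bounded $\cF_{j'}$-measurable variable. By the first bound of Proposition \ref{P:decor} at time $j'$, these pairs make a negligible contribution.

If $j'-j<QT$, then $|a-a_{j'}|\lesssim T<|a'-a_{j'}|$. By the second bound of Proposition \ref{P:decor} at time $j'$, we may replace $\varphi(ye^a)\varphi(ye^{a'})$ by $C_\varphi(a-a')$. Up to a negligible error, we conclude that
$$\EE R_T^2\leq n^{-2}\|\varphi\|_*^2\,\EE\vol(\Sigma_T).$$
Now $\vol(\Sigma_T)\lesssim nT^{r-1}$. If $T\geq C\sqrt n$, then $\Sigma_T$ is empty unless $\max_{0\leq j\leq3n}|a_j-j\lambda|\geq cT$. By (R3), $\EE\vol(\Sigma_T)\lesssim nT^{r-1}e^{-cT^2/n}$. Summing $\|R_T\|_2$ over the dyadic values $T\lesssim n$ gives \eqref{E:Z2}.
\end{proof}

\subsection{Entropy estimates}

If the bias is large compared with the fluctuations, then each scale $n$ distinguishes the flat of the walk from a Haar-random flat. Lemma \ref{L:pin} allows only a bounded amount of relative entropy per scale.

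\begin{proposition}\label{P:bound}
If $r=2$, then $b=0$. If $r=3$, there is $C$ such that $|b(\varphi)|\leq C\|\varphi\|_*$ for every test function $\varphi$.
\end{proposition}

\begin{proof}
We will choose large constants $L$ and $Q$, and then a small constant $\epsilon$, all independent of the test function. If the proposition fails, there is a test function with $b(\varphi)=1$ and $\|\varphi\|_*n^{(r-3)/4}\leq\epsilon$ for all large $n$.

Fix a smooth function $\zeta:\RR\to[0,1]$ which vanishes on $(-\infty,1/8]$ and equals $1$ on $[1/4,\infty)$. If $\epsilon$ is small in terms of $Q$, then \eqref{E:W}, \eqref{E:Haar} and \eqref{E:Z2} give, for large $n$ and $|x|\leq1$,
\begin{equation}\label{E:two}
\EE\,\zeta(Z_n(ye^x))\geq\frac45,\qquad\int_Ye^{Q\zeta(Z_n)}\leq2.
\end{equation}
Take $n_0$ large in terms of all the previous choices, and put
$$n_i=L^in_0,\qquad\Psi_I=\sum_{i=1}^I\zeta(Z_{n_i}).$$
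We claim that, for a suitable $L$,
\begin{equation}\label{E:exp}
\int_Ye^{Q\Psi_I}\leq3^I.
\end{equation}

The case $I=1$ is in \eqref{E:two}. For $I\geq2$, let $F=e^{Q\Psi_{I-1}}$ and $F'=e^{Q\zeta(Z_{n_I})}$, and let $v(z)$ be a one-parameter subgroup of a root group in $N$. Every positive root is at least $cn_I$ on the support of $\psi_{n_I}$. So, after decreasing $c$, right translation by $v(z)$ with $0\leq z\leq e^{cn_I}$ changes $F'$ by at most $e^{-cn_I}$. On the other hand, $\|F\|_{C^k}\leq e^{Cn_{I-1}}$. Here $c$ and $C$ do not depend on $\varphi$, $L$ or $Q$, because $n_0$ is large.

By \eqref{E:mix} with $q=2$, the average of $F$ over these translations is within $e^{Cn_{I-1}-c'n_I}$ of $\int F$ in $L^2(Y)$, for some $c'>0$. If $L$ is large, it follows that
$$\int FF'\leq\int F\int F'+1\leq3\int F.$$
This proves \eqref{E:exp} by induction.

Now let $n=\lceil C'n_I\rceil$, and let $(\tilde\xi,\tilde\eta)$ be the approximation of $(\xi,\eta)$ at time $n$ used in the proof of Proposition \ref{P:decor}. Let $x$ be independent and uniform in the unit ball of $\fa$. By Lemma \ref{L:pin} for $\mu$ and $\check\mu$, the law of $(\tilde\xi,\tilde\eta,x)$ has relative entropy at most
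$$2r\log n+C=2rI\log L+O(1)$$
with respect to the product $\mathbf m$ of $m$, $m$ and the law of $x$. Here and below, $O(1)$ is independent of $I$.

Choose $\delta_0$ with $\PP(\delta(\xi,\eta)\geq2\delta_0)\geq9/10$, and set
$$\Theta(\xi',\eta',x)=Q\,\one_{\{\delta(\xi',\eta')\geq\delta_0\}}\,\Psi_I(\Gamma s(\xi',\eta')e^x).$$
If $C'$ is large, then (R1), (F1) and \eqref{E:two} give $\EE\,\Theta(\tilde\xi,\tilde\eta,x)\geq QI/2$. The image in $Y/M$ of the restriction of $\mathbf m$ to $\{\delta\geq\delta_0\}$ has bounded density, so $\int e^\Theta\,d\mathbf m\lesssim3^I$ by \eqref{E:exp}. The variational inequality for relative entropy yields
$$\frac{QI}2\leq2rI\log L+I\log3+O(1).$$
If we chose $Q>4r\log L+2\log3$, this is false for large $I$.
\end{proof}

In rank three, we improve this bound by applying it to a quadratic expression in $\varphi$, in the spirit of \cite{Lac}.

\begin{proposition}\label{P:three}
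If $r=3$, then $b=0$.
\end{proposition}

\begin{proof}
Fix a test function $\varphi$. Then $\varphi_n=\varphi Z_n-\int\varphi Z_n$ is again a test function, and $\int\varphi Z_n=\int\psi_nC_\varphi$ is negligible. We first show that
\begin{equation}\label{E:square}
b(\varphi_n)=b(\varphi)^2\,\EE W_n+o(1).
\end{equation}
We split the integral over $t$ defining $b(\varphi_n)$ into three ranges. Let $T_0,q$ be as in Lemma \ref{L:Z}. Fix $\epsilon>0$ so small that, for large $n$, the support of $\psi_n$ stays in $\fa^+$ when translated by any $|t|\leq\epsilon n$.

For $|t|\leq T_0$, Lemma \ref{L:local} shows that $f_t$ is $\cF_q$-measurable up to a negligible error. By \eqref{E:Z1} and \eqref{E:tail},
$$\int_{|t|\leq T_0}\EE[f_t\,Z_n(ye^t)]\,dt=b(\varphi)^2\,\EE W_n+O_\varphi(T_0^2n^{-1/4}).$$

Let $T_0<|t|\leq\epsilon n$. Moving $\xi$ while fixing $\eta$ multiplies $s(\xi,\eta)$ on the right by an element of $P$. For $a\in\fa^+$, the map $\mathrm{Ad}(e^{-a})$ does not expand the Lie algebra of $P$. Hence $Z_n(ye^t)$, which is $O_\varphi(n)$, has derivative $O_\varphi(n\delta^{-C})$ in $\xi$. Partition $\check B$ into $O(e^{d\epsilon'|t|})$ cells of diameter $e^{-\epsilon'|t|}$. In the factor $Z_n(ye^t)$, replace $\xi$ by a fixed point of its cell. By (R2), the error is negligible. On each cell, this factor now depends only on $\eta$, and Proposition \ref{P:decor} applies. For small $\epsilon'$, the contribution of this range is negligible.

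For $|t|>\epsilon n$, write
$$\varphi_n(ye^t)=\int_\fa\psi_n(a)\big(\varphi(ye^t)\varphi(ye^{t+a})-C_\varphi(a)\big)\,da.$$
Since $|t+a|\lesssim|t|$, the second bound of Proposition \ref{P:decor} shows that this range is negligible too. This proves \eqref{E:square}.

Now let $n_i=4^in_0$ with $n_0$ large, and put $\varphi'=\sum_{i=1}^I\varphi_{n_i}$ and $\Lambda=\sum_{i=1}^I\psi_{n_i}$. The supports of the $\psi_{n_i}$ are disjoint, so $0\leq\Lambda\leq1$ and $\|\Lambda\|_2^2\lesssim I$. Expanding the fourth moment in cumulants gives
\begin{multline*}
C_{\varphi'}(x)=\iint\Lambda(a)\Lambda(a')\Big(C_\varphi(x)C_\varphi(x+a'-a)\\
+C_\varphi(x+a')C_\varphi(x-a)+\Cum(0,a,x,x+a')\Big)\,da\,da',
\end{multline*}
where the last term is the cumulant of the four indicated translates of $\varphi$. Take absolute values and integrate in $x$. By Young's inequality, each of the first two terms contributes at most $\|\varphi\|_*^4\|\Lambda\|_2^2$. By \eqref{E:cum}, the third contributes $O_\varphi(1)$. Thus $\|\varphi'\|_*\lesssim_\varphi\sqrt I$.

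If $b(\varphi)\neq0$, then \eqref{E:W} and \eqref{E:square} give $b(\varphi')\geq b(\varphi)^2I/4$ when $n_0$ is large. For large $I$, this contradicts Proposition \ref{P:bound}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{T:rigid}]
Lemma \ref{L:dim} shows that (1) implies (2). If (2) holds, the bias vanishes by Propositions \ref{P:bound} and \ref{P:three}, and Proposition \ref{P:ball} gives (3). The mass distribution principle shows that (3) implies (1).

Assume (3), and let $F(\gamma)$ be the left side of \eqref{E:hit}. The strong Markov property gives $\nu\geq F(\gamma)\,\gamma\nu$, and hence $\nu\geq F(\gamma)^n\gamma^n\nu$. By (R2), there is $\epsilon>0$ such that $\nu(B_g^\epsilon)\geq1/2$ for every $g\in G$. Cover $\gamma^nB_{\gamma^n}^\epsilon$ by balls of radius $e^{-C_\gamma n}$ as in (F2). By (3),
$$\tfrac12F(\gamma)^n\leq\nu(\gamma^nB_{\gamma^n}^\epsilon)\lesssim_\gamma n^{r-1}e^{-\chi(\kappa(\gamma^n))}.$$
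Taking $n$-th roots and letting $n\to\infty$ proves \eqref{E:hit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Theorem \ref{T:rigid}, $\cE$ is the set of extremal measures. The function $h-\chi(\lambda)$ is nonpositive and upper semicontinuous on $\Delta$, so $\cE$ is closed.

Let $\mu_0\in\cE$, and let $\mathcal U$ be given by Proposition \ref{P:analytic}. If $\mu\in\mathcal U$ is extremal, then $b_\mu=0$ by Propositions \ref{P:bound} and \ref{P:three}. Conversely, if $b_\mu=0$, then $\dim\nu=d$ by Proposition \ref{P:ball}. Hence
$$\cE\cap\mathcal U=\{\mu\in\mathcal U\ :\ b_\mu(\varphi)=0\text{ for every test function }\varphi\}.$$
These functions are holomorphic on a common complex neighborhood of $\mu_0$, so $\cE$ is a real analytic set. Since $\Delta$ is connected, either $\cE=\Delta$, or $\cE$ is nowhere dense and has measure zero.

Suppose that $J(s)\neq0$ for some $s\in S$, so that $e^{-\chi(J(s))}<1$. Any $\mu$ with $\mu(s)>e^{-\chi(J(s))}$ violates \eqref{E:hit}, and therefore $\cE\neq\Delta$.

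Finally, let $S=S^{-1}$. The same alternative holds in the simplex of symmetric measures. Let a symmetric $\mu$ tend to the uniform measure on $\{s,s^{-1}\}$. The probability of hitting $s$ tends to $1$, because the simple random walk on $\mathbb Z$ is recurrent. So \eqref{E:hit} fails for some symmetric $\mu\in\Delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:SL}]
The semigroup generated by $S$ is Zariski-dense, since its Zariski closure is a group. If the group generated by $S$ is a lattice, Theorem \ref{T:main} applies. Otherwise, it is a discrete Zariski-dense subgroup of infinite covolume in a group with property (T). In that case the hitting measure is singular for all weights, by \cite{KZ}.
\end{proof}

\end{document}
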